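\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\bL}{\mathbf L}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Ric}{Ric}

\title{Linear stability of Majumdar--Papapetrou multi-black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

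\begin{document}

\begin{abstract}
We consider the Einstein--Maxwell equations linearized about a Majumdar--Papapetrou spacetime with any number of black holes, of arbitrary masses and positions. No symmetry is assumed. In every spacetime dimension at least four, we show that a gauge-invariant curvature tensor obeys a closed wave system, and that for all finite-energy data it stays bounded and decays locally. In particular there are no growing modes. In dimension four we control the entire perturbation: in a suitable gauge it is a linearized Majumdar--Papapetrou solution with moving centres, plus a remainder of bounded energy. The velocities of the centres converge, and the remainder converges locally. The proof identifies the background with a flat Weyl structure. This turns the energy into a sum of squares and takes the place of separation of variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
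\tableofcontents

\section{Introduction}

The Majumdar--Papapetrou (MP) spacetimes \cite{Maj,Pap,HH} describe several extremal charged black holes in equilibrium. In four dimensions, under standard global hypotheses, they are the only static electrovacuum black holes with a disconnected horizon \cite{CT}. They saturate the Gibbons--Hull inequality between mass and charge \cite{GH}, and are therefore expected to be stable. To our knowledge, however, even the absence of exponentially growing perturbations has not been proved for two or more holes. A general configuration has no spatial symmetry, and the Regge--Wheeler and Teukolsky reductions are not available. In this paper we prove linear stability of the exterior for every configuration.

\subsection{The background and linearization}
Let $n\ge3$ be the space dimension, $m:=n-2$ and $\kappa:=(n-1)(n-2)$. We normalize the Einstein--Maxwell equations as
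\begin{equation}\label{EM}
\mathbf{Ric}_{\mu\nu}=\kappa\Big(\mathbf F_{\mu\alpha}\mathbf F_\nu{}^\alpha-\frac{\mathbf F_{\alpha\beta}\mathbf F^{\alpha\beta}}{2(n-1)}\mathbf g_{\mu\nu}\Big),\qquad d\mathbf F=0,\qquad d{*}\mathbf F=0.
\end{equation}
Fix distinct centres $x_1,\dots,x_J\in\R^n$ and masses $M_a>0$. On $\Sigma:=\R^n\setminus\{x_1,\dots,x_J\}$ set
\[
U=e^{m\psi}:=1+\sum_a\frac{M_a}{|x-x_a|^m},\qquad N:=U^{-1},\qquad \theta:=d\psi,\qquad c:=Ne^{-\psi}=e^{-(n-1)\psi}.
\]
With $\delta$ the Euclidean metric, the MP exterior is $\R\times\Sigma$ with
\[
\mathbf g=-N^2dt^2+e^{2\psi}\delta,\qquad \mathbf F=N\,dt\wedge\theta .
\]
Let $\rho:=\min_a|x-x_a|$. Then
\begin{equation}\label{bg}
e^\psi\simeq1+\rho^{-1},\qquad |\pa^j\theta|\lesssim\rho^{-1-j}(1+\rho)^{-m}.
\end{equation}
The optical metric $g_o:=c^{-2}\delta$ is complete and $\mathbf g=N^2(-dt^2+g_o)$. Hence $\{t=0\}$ is a Cauchy surface. It has one Euclidean end, and one cylindrical end for each horizon.

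We parametrize a perturbation by $u=(h,X,k,B,\nu,\beta)$. To first order in $\varepsilon$, the spatial metric, electric field, second fundamental form and lapse are
\[
g=e^{2\psi}(\delta+\varepsilon h),\qquad E=\theta+\varepsilon X,\qquad K=\varepsilon Ue^{2\psi}k,\qquad \mathcal N=N(1+\varepsilon m\nu).
\]
The magnetic two-form is $\varepsilon B$ and the shift is $\varepsilon\beta$. We write $q=(h,X)$ and $p=(k,B)$.

Tensors are identified with their Cartesian components. Unless stated otherwise, traces, contractions and integrals are Euclidean. A dot is the sum over all indices, $(\pa X)_{ij}=\pa_iX_j$, $(dX)_{ij}=\pa_iX_j-\pa_jX_i$, $(X\wedge Y)_{ij}=X_iY_j-X_jY_i$ and $(\dv B)_j=\pa_iB_{ij}$. The subscript ``loc'' refers to compact subsets of $\Sigma$. Constants may depend on the background.

A \emph{solution} is a smooth solution of the linearization of \eqref{EM} on $\R\times\Sigma$. It is \emph{pure gauge} if it is a Lie derivative of $(\mathbf g,\mathbf F)$. Define
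\[
\|q\|^2:=\int|\pa h|^2+\rho^{-2}|h|^2+|X|^2,\qquad \|p\|^2:=\int c^{-2}|k|^2+\frac\kappa2e^{-2\psi}|B|^2 .
\]
A solution has \emph{finite energy} if $\|u(0)\|:=\|q(0)\|+\|p(0)\|<\infty$. This allows data with the usual falloff at infinity that are bounded, with one derivative, along the cylinders. In particular masses, charges and spins may be perturbed. Nothing is assumed about the gauge, or about the behaviour at the ends for $t\neq0$.

\subsection{Main results}
Let $S[h]$ be the linearized Schouten tensor of $\delta$, so that
\[
mS[h]=\Ric[h]-\frac{\tr\Ric[h]}{2(n-1)}\delta,\qquad \Ric[h]=-\tfrac12\Delta h+\sym\pa\dv h-\tfrac12\pa^2\tr h .
\]
Our basic quantity is the non-symmetric tensor
\begin{equation}\label{defP}
P=P[q]:=S[h]+\pa X .
\end{equation}
It measures the deviation from the MP family. Indeed, by Lemma~\ref{pot} below, finite-energy data have $P=0$ exactly when $q$ arises, up to a diffeomorphism, from a harmonic variation of $U$.

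We write $*$ for linear combinations of contractions with constant coefficients depending only on $n$.

\begin{theorem}[Decoupling]\label{thmA}
The tensor $P$ vanishes on pure gauge solutions. For every solution it satisfies a closed system
\begin{equation}\label{wave}
c^{-2}\pa_t^2P=\Delta P+\theta*\pa P+\pa\theta*P+\theta*\theta*P .
\end{equation}
\end{theorem}

\begin{theorem}[Boundedness and decay]\label{thmB}
Let $n\ge3$ and let $u$ be a finite-energy solution. Then
\[
\sup_{t\in\R}\|P(t)\|_{\dot H^{-1}(\R^n)}\lesssim\|u(0)\|,\qquad P(t)\to0\ \text{ in }H^{-1}_{\loc}\ \text{ as }t\to\pm\infty .
\]
If $q(0)$ and $p(0)$ have compact support in $\Sigma$, then $P(t)\to0$ in $C^\infty_{\loc}$.
\end{theorem}

\begin{cor}[Mode stability]\label{corC}
Let $n\ge3$ and $\omega\in\mathbb C\setminus\{0\}$. Every complex finite-energy solution of the form $e^{-i\omega t}u_0(x)$ is pure gauge.
\end{cor}

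There is no restoring force between the holes, so a statement about the metric itself must allow them to drift. For $n=3$, varying $M_a$ by $\mu_a$ and $x_a$ by $z_a$ changes $U$ by
\[
w_{\mu,z}:=\sum_a\Big(\frac{\mu_a}{|x-x_a|}+M_a\frac{z_a\cdot(x-x_a)}{|x-x_a|^3}\Big).
\]
The corresponding static solution $u_{\mu,z}$ has $h=2Nw_{\mu,z}\delta$, $X=d(Nw_{\mu,z})$, $\nu=-Nw_{\mu,z}$ and $k=B=\beta=0$.

\begin{theorem}[Linear stability in four dimensions]\label{thmD}
Let $n=3$ and let $u$ be a finite-energy solution. There are $\mu\in\R^J$, $z\in C^1(\R;\R^{3J})$, and a gauge transformation of class $C^1(\R;C^\infty(\Sigma))$, after which
\[
u(t)=u_{\mu,z(t)}+(\tilde h,\tilde X,k,B,\tilde\nu,\beta)(t)
\]
and the following hold.
\begin{enumerate}
\item Boundedness: for all $t\in\R$,
\[
\|(\tilde h,\tilde X)\|+\|(k,B)\|+\|N^{1/2}\pa\tilde\nu\|_{L^2}+\|\rho^{-1}\pa\beta\|_{L^2}+|\mu|+|\dot z|\lesssim\|u(0)\|.
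\]
\item Convergence: as $t\to\pm\infty$, the velocity $\dot z(t)$ has a limit $v$, and
\[
(\tilde h,\tilde X,k,B,\tilde\nu,\beta)(t)\to u_\infty=(0,0,k_\infty,B_\infty,0,\beta_\infty).
\]
Here $\tilde h,\tilde\nu,\beta$ converge in $H^1_{\loc}$, and $\tilde X,k,B$ converge in $L^2_{\loc}$.
\item Final states: $u_{\mu,tv}+u_\infty$ solves the linearized equations in distributions. Modulo pure gauge, these final states form a finite-dimensional space.
\end{enumerate}
\end{theorem}

The decay statements concern compact subsets of the exterior, and no rate is claimed. On the horizons even scalar waves are subject to the Aretakis instability \cite{Are}, and some configurations have stable photon orbits \cite{DS}.

\subsection{Outline of the proofs of Theorems~\ref{thmA}, \ref{thmB} and \ref{thmD}}
A Weyl structure is a pair $(g,E)$ modulo $(g,E)\sim(e^{2f}g,E+df)$. The MP data $(e^{2\psi}\delta,d\psi)$ represent the flat structure $(\delta,0)$, whatever the masses and centres, and $P$ is the linearized Schouten tensor of the Weyl structure. As a result, the potential energy is a form with \emph{constant} coefficients, and the ordinary Fourier transform shows that it is comparable to $\|P\|_{\dot H^{-1}}^2$. The kinetic energy is a square in maximal slicing. The evolution therefore defines a unitary group.

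The generator of this group is nonlocal, while \eqref{wave} is local but has no evident self-adjoint structure. We use the two together. A Rellich-type theorem for \eqref{wave} excludes nonzero eigenvalues, and complex scaling of \eqref{wave} at all $J+1$ ends excludes singular continuous spectrum. A virial identity shows that $P$ vanishes on the kernel. Duality then extends the conclusions to all finite-energy solutions. For $n=3$ we recover the metric from $P$ by weighted singular integral estimates, which leave undetermined only a monopole and a dipole at each centre.

\subsection{Related works}
For a single Reissner--Nordstr\"om black hole, mode stability in four dimensions is due to Moncrief \cite{Mon}; see \cite{KI} for higher dimensions. Giorgi \cite{Gio} proved linear stability in the subextremal range, following \cite{DHR} for Schwarzschild. In the extremal case $J=1$, $n=3$, Apetroaie \cite{Ape} obtained decay rates and horizon instabilities for gauge-invariant quantities. It is noted in \cite{AKU} that no statement is known for the gauge-dependent sector, so Theorem~\ref{thmD} appears to be new even for one hole. For $J\ge2$, scalar test fields were studied in \cite{Are,Ass}, and slow motions of the holes were described formally in \cite{GR,FE}.

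The canonical energy method is due to Hollands and Wald \cite{HW}; see \cite{Kei} for charged black holes. From Prabhu and Wald \cite{PW} we take the splitting into kinetic and potential energy, and the idea that the kinetic part is positive. Positivity of the potential part is an infinitesimal form of the mass--charge inequality; see \cite{GH} and, for all dimensions and cylindrical ends, \cite{Rau}. Positive mass theorems for Weyl structures, and for the related $X$-ADM mass, are proved in \cite{Vas,MO,McC}. We do not use these nonlinear theorems. Factoring a linearized energy at a Bogomolny bound and passing to a simpler partner equation is a technique from the theory of self-dual solitons; see \cite{LPPSS} for vortices. We also use York's decomposition \cite{Yor}, Kato's growth argument \cite{Kat}, and complex scaling \cite{AC,Hun}.

\subsection{Organization of the paper}
Section~\ref{s2} derives the linearized system and proves Theorem~\ref{thmA}. Section~\ref{s3} constructs the energy space. Section~\ref{s4} determines the spectrum and proves Theorem~\ref{thmB} and Corollary~\ref{corC}. Theorem~\ref{thmD} is proved in Section~\ref{s5}. The appendix contains the Hardy inequalities and the Rellich-type lemma.

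\section{Factorization and the Decoupled System}\label{s2}

\subsection{The linearized equations}
For a function $f$ and a vector field $\xi$, put
\[
Wf:=(2f\delta,df),\qquad L\xi:=(2\sym\pa\xi,0),\qquad G\xi:=L\xi+W(\xi\cdot\theta).
\]
Since $S[2f\delta]=-\pa^2f$ and $S[\sym\pa\xi]=0$, we have
\begin{equation}\label{Pinv}
P[Wf]=P[L\xi]=0 .
\end{equation}
Define
\begin{align*}
\cD p&:=\big(-2k,\ N\dv(e^{-2\psi}B)-2k\theta+(\tr k)\theta\big),\\
\cT[P,Z]&:=\Big(mc^2\big(P-\pa Z+(n-1)(\theta\otimes Z+Z\otimes\theta)-(\theta\cdot Z)\delta\big),\ d(NZ)\Big),
\end{align*}
and $\cT q:=\cT[P[q],X]$. Thus $\cT(q+W\nu)=\cT[P[q],X+d\nu]$. When $\tr P=0$, the trace of the first component of $\cT[P,Z]$ is
\begin{equation}\label{trT}
mc^2(-\dv Z+m\,\theta\cdot Z)=-mc^2U\dv(NZ).
\end{equation}
The linearized electric flux density $\sqrt g\,E^j$ is $\Phi[q]:=U(X-h\theta+\frac12(\tr h)\theta)$. A pair $q$ is determined by $h$ and $\Phi[q]$, and
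\begin{equation}\label{flux}
\Phi[Wf]=d(Uf),\qquad\Phi[G\xi]=\dv(\xi\wedge U\theta),\qquad\Phi[\cD p]=\dv(e^{-2\psi}B).
\end{equation}

\begin{lemma}\label{lin}
The linearization of \eqref{EM} consists of the evolution equations
\begin{equation}\label{evol}
\dot q=\cD p+G\beta,\qquad \dot p=\cT(q+W\nu),
\end{equation}
the Gauss law $\dv\Phi[q]=0$, and, with $\pi:=c^{-2}(k-(\tr k)\delta)$, the constraints
\begin{equation}\label{con}
\tr P[q]=0,\qquad dB=0,\qquad \pa_j\pi_{ij}-\theta_i\tr\pi+\kappa UB_{ij}\theta_j=0 .
\end{equation}
The pure gauge solution generated by $m\tau\pa_t+\xi$ is
\begin{equation}\label{gauge}
q=G\xi,\qquad p=\cT W\tau,\qquad\nu=\dot\tau-\xi\cdot\theta,\qquad\beta=\dot\xi-mc^2\nabla\tau .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\nabla$, norms and raised indices refer to $g$. Up to terms quadratic in $K$, the magnetic field and the shift, the $n+1$ form of \eqref{EM} is
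\begin{gather*}
\pa_tg=-2\mathcal NK+\varepsilon\mathcal L_\beta g,\qquad \pa_t(\sqrt gE^j)=\varepsilon\pa_i(\mathcal N\sqrt gB^{ij})+\varepsilon\mathcal L_\beta(\sqrt gE^j),\qquad\varepsilon\pa_tB=d(\mathcal NE),\\
\pa_tK=\mathcal NT,\qquad T:=\Ric_g-\mathcal N^{-1}\nabla^2\mathcal N+\kappa E\otimes E-m|E|^2g,\\
R_g=\kappa|E|^2,\qquad\nabla^jE_j=0,\qquad dB=0,\qquad\nabla^j\big(K_{ij}-(\tr_gK)g_{ij}\big)=-\varepsilon\kappa B_{ij}E^j .
\end{gather*}
The equations for $\dot q$ and $\dot B$, the Gauss law, and the last two constraints in \eqref{con} follow by substitution.

For the others, let $S_g$ be the Schouten tensor of $g$, and put
\[
\mathcal P(g,E):=S_g+\nabla E+E\otimes E-\tfrac12|E|^2g .
\]
The law $S_{e^{2f}g}=S_g-\nabla^2f+df\otimes df-\frac12|df|^2g$ gives $\mathcal P(e^{2f}g,E+df)=\mathcal P(g,E)$. Therefore
\[
\mathcal P(g,E)=\mathcal P(\delta+\varepsilon h,\varepsilon X)=\varepsilon P[q]+O(\varepsilon^2).
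\]
Since $\tr_g\mathcal P=(R_g-\kappa|E|^2)/(2n-2)+\nabla^jE_j$, the Hamiltonian constraint is equivalent to $\tr P=0$ once the Gauss law holds.

Next, $Y:=d\log\mathcal N+mE$ equals $\varepsilon mZ+O(\varepsilon^2)$, where $Z=X+d\nu$. We eliminate $d\log\mathcal N$ from $T$ and use the Hamiltonian constraint and $\kappa-m^2=m$. This gives
\[
T=m\sym\mathcal P-\sym\nabla Y+m(Y\otimes E+E\otimes Y)+O(\varepsilon^2).
\]
On the background, $\nabla Z=\pa Z-\theta\otimes Z-Z\otimes\theta+(\theta\cdot Z)\delta$. The tensor $P-\pa Z$ is symmetric, and $\varepsilon\dot k=c^2T$ to first order. The equation for $\dot k$ follows.

Finally, the formulas for $\nu$ and $\beta$ in \eqref{gauge} are read off from the Lie derivative of $\mathbf g$. Those for $q$ and $p$ are the right-hand sides of the $n+1$ evolution equations on the background data, with lapse $mN\tau$ and shift $\xi$.
\end{proof}

The Gauss law only selects a representative of the Weyl structure, and it is convenient to drop it. A \emph{reduced solution} consists of smooth fields $(q,p,\nu,\beta,\sigma)$ satisfying \eqref{con} and
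\begin{equation}\label{red}
\dot q=\cD p+L\beta+W\sigma,\qquad\dot p=\cT(q+W\nu).
\end{equation}
Every solution is a reduced solution, with $\sigma=\beta\cdot\theta$. A reduced solution is \emph{localized} if, on each bounded time interval, all its fields are supported in a fixed compact subset of $\Sigma$.

\subsection{The energy}
Let $\cE:=\cU+\cK$, where
\begin{align*}
\cU(q,q')&:=\int\frac m2\big(S[h]-(\tr S[h])\delta\big)\cdot h'+\kappa X\cdot X',\\
\cK(p,p')&:=\int c^{-2}(k\cdot k'-\tr k\tr k')+\frac\kappa2e^{-2\psi}B\cdot B' .
\end{align*}
The operator $m(S-(\tr S)\delta)$ is the linearized Einstein tensor of $\delta$. It is formally self-adjoint and divergence-free, so both forms are symmetric.

\begin{lemma}\label{ids}
Assume that the fields are smooth and that one argument in each pairing has compact support in $\Sigma$. In (b) and (c) this refers to $q$, $p$, or the parameter $f$, $\xi$, $\tau$.
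\begin{enumerate}
\item[(a)] $\cU(q,\cD p)=-\cK(\cT q,p)$.
\item[(b)] $\cU(q,L\xi)=0$ and $\cU(q,Wf)=-\kappa\int f\tr P[q]$.
\item[(c)] If $p$ satisfies the last constraint in \eqref{con}, then $\cK(p,\cT W\tau)=0$.
\end{enumerate}
Consequently $\cE(u(t),u'(t))$ is constant for any two reduced solutions, one of which is localized.
\end{lemma}

\begin{proof}
Subtracting the trace from the first component of $\cT q$, we get
\[
\cK(\cT q,p)=\int m\big(S[h]-(\tr S[h])\delta\big)\cdot k+\kappa\big(2k(\theta,X)-(\theta\cdot X)\tr k\big)+\frac\kappa2e^{-2\psi}d(NX)\cdot B .
\]
The last term integrates to $-\kappa\int NX\cdot\dv(e^{-2\psi}B)$, which proves (a). Part (b) is an integration by parts. For (c), let $\xi=-mc^2\nabla\tau$. Since $dc=-(n-1)c\,\theta$,
\[
\cT W\tau=\big(\sym\pa\xi+(\xi\cdot\theta)\delta,\ e^{n\psi}\theta\wedge\xi\big).
\]
Hence $\cK(p,\cT W\tau)=-\int\xi_i(\pa_j\pi_{ij}-\theta_i\tr\pi+\kappa UB_{ij}\theta_j)=0$.

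Now insert \eqref{red} into $\frac d{dt}\cE(u,u')$. The terms containing $\beta,\sigma,\nu$ vanish by (b), (c) and \eqref{con}. The others cancel by (a).
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
Gauge invariance follows from \eqref{Pinv} and \eqref{gauge}. We prove \eqref{wave} for every reduced solution. Let
\[
Z:=X+d\nu,\qquad\hat S:=S[h+2\nu\delta]=P-\pa Z .
\]
Then $\tr\hat S=-\dv Z$ and $dZ=P-P^t$. The Bianchi identity $\dv\hat S=d\tr\hat S$ gives
\[
-2mS[\hat S]=\Delta\hat S-\pa^2\tr\hat S .
\]
By \eqref{Pinv} and \eqref{red}, $\pa_t^2P=P[\cD\dot p]$, where
\[
\cD\dot p=c^2\big(-2m\hat S+\theta*Z,\ \ \Delta Z-d\dv Z+\theta*\hat S+\theta*\pa Z+\pa\theta*Z+\theta*\theta*Z\big).
\]
The terms of $c^{-2}P[\cD\dot p]$ that contain neither $\theta$ nor its derivatives add up to
\[
\Delta\hat S+\pa^2\dv Z+\pa\Delta Z-\pa^2\dv Z=\Delta P .
\]
The remaining terms have order at most one in $\hat S$ and at most two in $Z$. In them we substitute $\hat S=P-\pa Z$. For $j=1,2$, the tensor $\pa^jZ$ is its total symmetrization plus a constant linear combination of components of $\pa^{j-1}dZ=\pa^{j-1}(P-P^t)$. Thus
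\[
c^{-2}\pa_t^2P=\Delta P+\theta*\pa P+\pa\theta*P+\theta*\theta*P+\sum_{j=0}^2d_j(x)\sym(\pa^jZ),
\]
where $\sym$ is total symmetrization and the linear maps $d_j(x)$ do not depend on the solution.

Apply this identity to \eqref{gauge} with $\xi=0$. Then $P=0$ and $Z=d\dot\tau$. At a given point the symmetric tensors $\pa\dot\tau$, $\pa^2\dot\tau$, $\pa^3\dot\tau$ are arbitrary. Hence each $d_j$ vanishes on totally symmetric tensors, and \eqref{wave} follows. \qed

\section{The Energy Space}\label{s3}

Fix cutoffs $\chi_j\in C_c^\infty(\Sigma)$ that equal $1$ on an exhausting sequence of compact sets and satisfy $|\pa^l\chi_j|\lesssim\rho^{-l}$. Together with Lemma~\ref{hardy}(a), they show that $C_c^\infty(\Sigma)$ is dense in $\dot H^1(\R^n)$, and that $\|q\|<\infty$ is equivalent to $q\in\dot H^1\times L^2$. In particular, an element of $\dot H^{-1}(\R^n)$ is determined by its restriction to $\Sigma$.

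\subsection{Positivity}

\begin{lemma}\label{pot}
Let $q\in\dot H^1\times L^2$ and $\tr P[q]=0$. Then
\begin{equation}\label{york}
q=(h^{TT},X^T)+Wf+L\xi,
\end{equation}
where $h^{TT}$ is trace-free, and $h^{TT}$, $X^T$ are divergence-free. The fields $h^{TT}$, $f$, $\pa\xi$ are obtained from $h$ by Fourier multipliers that are homogeneous of degree zero and smooth off the origin. Moreover
\begin{equation}\label{PTT}
P[q]=-\frac1{2m}\Delta h^{TT}+\pa X^T,\qquad\cU(q,q)=\frac14\|\pa h^{TT}\|_{L^2}^2+\kappa\|X^T\|_{L^2}^2\simeq\|P[q]\|_{\dot H^{-1}}^2 .
\end{equation}
\end{lemma}

\begin{proof}
At a frequency $\zeta\ne0$, a symmetric matrix is uniquely the sum of a trace-free matrix annihilating $\zeta$, a multiple of $\delta$, and a matrix $\sym(\zeta\otimes a)$. This defines $h^{TT}$, $f$ and $\pa\xi$. Put $X^T:=X-df$. Then \eqref{Pinv} gives the formula for $P$, and $\dv X^T=\tr P=0$.

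The form $\cU$ and Lemma~\ref{ids}(b) extend to $\dot H^1\times L^2$ by continuity. So $Wf$ and $L\xi$ do not contribute to $\cU(q,q)$. Finally, the two terms of $P$ are orthogonal at each frequency.
\end{proof}

Let $\cV$ be the completion of $C_c^\infty(\Sigma)$ in the norm $\|N^{1/2}\pa\tau\|_{L^2}$. By Lemma~\ref{hardy}(a), its elements satisfy $N^{1/2}\rho^{-1}\tau\in L^2$. Since $N\le1$, we have $\dot H^1\subset\cV$.

\begin{lemma}\label{kin}
Let $p\in C_c^\infty(\Sigma)$ satisfy the last two constraints in \eqref{con}. There is a unique $\tau\in\cV$ for which the first component of $p^\flat:=p+\cT W\tau$ is trace-free. It is smooth, and
\[
\|p+\cT W(\chi_j\tau)-p^\flat\|\to0,\qquad\cK(p,p)=\|p^\flat\|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{trT}, the condition is $m\dv(N\nabla\tau)=Nc^{-2}\tr k$. The Lax--Milgram lemma gives a unique solution in $\cV$, which is smooth by elliptic regularity.

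Let $p_j=(k_j,B_j):=p+\cT W(\chi_j\tau)$. For large $j$, the function $\tr k_j$ is supported in $\operatorname{supp}\pa\chi_j$, and there
\[
c^{-1}|\tr k_j|\lesssim e^{-\psi}N(\rho^{-1}|\pa\tau|+\rho^{-2}|\tau|)\lesssim N^{1/2}(|\pa\tau|+\rho^{-1}|\tau|)
\]
by \eqref{bg}. Hence $c^{-1}\tr k_j\to0$ in $L^2$. Pure gauge data satisfy the constraints. Lemma~\ref{ids}(c) therefore gives $\cK(p_j,p_j)=\cK(p,p)$ and $\cK(p_j-p_l,p_j-p_l)=0$. For any $p'$,
\[
\|p'\|^2=\cK(p',p')+\|c^{-1}\tr k'\|_{L^2}^2 .
\]
It follows that $(p_j)$ is Cauchy and that $\|p_j\|^2\to\cK(p,p)$. The limit is $p^\flat$, since $p_j=p^\flat$ on any given compact set for large $j$.
\end{proof}

\subsection{The unitary group}
Let $\cC$ be the space of $(q,p)\in C_c^\infty(\Sigma)$ satisfying \eqref{con}.

\begin{lemma}\label{exist}
Each element of $\cC$ is the initial value of a localized reduced solution.
\end{lemma}

\begin{proof}
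We use the standard Cauchy theory for the linearized equations on a globally hyperbolic background. It comes from the reduction to a linear hyperbolic system in wave gauge, cf.\ \cite[Ch.~VI]{CB}, and has two parts. First, smooth data satisfying all the linearized constraints extend to a smooth solution. Second, a solution whose data $(q,p)$ vanish on an open set $O\subset\Sigma$ is pure gauge on the domain of dependence $D(O)$, with a generator that vanishes on $O$.

Let $(q,p)\in\cC$ be supported in a compact set $Q$, and let $O=\Sigma\setminus Q$. Choose a smooth $w$ on $\R^n$ with $\Delta w=-\dv\Phi[q]$. By \eqref{Pinv} and \eqref{flux}, the data $(q+W(Nw),p)$ satisfy all the constraints, so they extend to a solution.

Subtract from it the static reduced solution with $q=W(Nw)$, $\nu=-Nw$ and all other fields zero. The latter is a true solution on $\R\times O$, where $w$ is harmonic. The difference is a reduced solution with data $(q,p)$, and it is pure gauge on
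\[
D(O)=\{\operatorname{dist}_{g_o}(x,Q)>|t|\}.
\]
Multiply the generator by a smooth cutoff supported in $D(O)$ and equal to $1$ where $\operatorname{dist}_{g_o}(x,Q)\ge|t|+1$. Subtracting the resulting pure gauge solution does not change the data. What remains is localized, because $g_o$ is complete.
\end{proof}

By Lemmas~\ref{pot} and \ref{kin}, $\cE\ge0$ on $\cC$. Let $\cH$ be the complexified completion of $\cC$ modulo null vectors. By Lemmas~\ref{ids} and \ref{exist}, the evolution induces a well-defined, strongly continuous unitary group $e^{-itA}$ on $\cH$. The quantities $P$, $h^{TT}$, $X^T$ and $p^\flat$ extend to bounded linear functions of $\mathbf u\in\cH$, and
\begin{equation}\label{norm}
\|\mathbf u\|_\cH^2\simeq\|P\|_{\dot H^{-1}}^2+\|p^\flat\|^2 .
\end{equation}
Let $Z^\flat=X^T+d\zeta$, with $\zeta\in\cV$, be the projection of $X^T$ onto the orthogonal complement of $d\cV$ in $L^2(N\,dx)$. It is the unique element of $X^T+d\cV$ with $\dv(NZ^\flat)=0$.

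\begin{lemma}\label{orbit}
Along every orbit $e^{-itA}\mathbf u$, equation \eqref{wave} and the identity
\begin{equation}\label{pflat}
p^\flat(t)-p^\flat(0)=\int_0^t\cT[P,Z^\flat]\,ds
\end{equation}
hold in distributions. The set $\{(P(t),p^\flat(t)):t\in\R\}$ is precompact in $H^{-1}_{\loc}\times L^2_{\loc}$.
\end{lemma}

\begin{proof}
By density and unitarity it suffices to consider a localized reduced solution. With $\tau(t)$ as in Lemma~\ref{kin}, we have $\pa_tp^\flat=\cT[P,Z]$ for $Z=X+d(\nu+\dot\tau)\in X^T+d\cV$. By \eqref{trT}, $\dv(NZ)=0$. Hence $Z=Z^\flat$, which proves \eqref{pflat}.

The time derivative of a localized reduced solution is again one. So $\pa_tP$ is bounded in $\dot H^{-1}$ and $\pa_tp^\flat$ is bounded in $L^2_{\loc}$. These bounds, and those below, are uniform in $t$.

The second component of $\pa_tp^\flat$ is $d(NZ^\flat)$, and $\dv(NZ^\flat)=0$. Thus $Z^\flat$ is bounded in $H^1_{\loc}$. The first component then bounds $P$ in $L^2_{\loc}$.

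Write $p^\flat=(k,B)$ and $\cD p^\flat=(-2k,Y)$. Since $\tr k=0$, the constraints bound $\dv k$ in $L^2_{\loc}$. By gauge invariance $\pa_tP=P[\cD p^\flat]$, so $m^{-1}\Delta k+\pa Y$ is bounded in $H^{-1}_{\loc}$. Its trace and antisymmetric part bound $\dv Y$ and $dY$ in $H^{-1}_{\loc}$. As $Y$ itself is bounded in $H^{-1}_{\loc}$, it is bounded in $L^2_{\loc}$. It follows that $k$ is bounded in $H^1_{\loc}$. The bound on $Y$ also controls $\dv B$, and $dB=0$, so $B$ is bounded in $H^1_{\loc}$. Rellich's compactness theorem finishes the proof.
\end{proof}

Local observations of $P$ are represented by elements of $\cC$. Given a real two-tensor $\varphi\in C_c^\infty(\Sigma)$, define $q_\varphi=(h_\varphi,X_\varphi)$ by
\[
\tfrac m2\big(h_\varphi-(\tr h_\varphi)\delta\big)=\sym\varphi,\qquad\kappa X_\varphi=-\dv\varphi .
\]
Then, for every smooth $q$,
\begin{equation}\label{test}
\cU(q,q_\varphi)=\langle P[q],\varphi\rangle:=\int P[q]\cdot\varphi .
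\end{equation}
Taking $q=Wf$ and using \eqref{Pinv} and Lemma~\ref{ids}(b), we find $\tr P[q_\varphi]=0$. Hence $\mathbf u_\varphi:=(q_\varphi,0)\in\cC$, and $(\mathbf u,\mathbf u_\varphi)_\cH=\langle P[\mathbf u],\varphi\rangle$ for all $\mathbf u\in\cH$.

\section{Spectral Theory and Decay}\label{s4}

\begin{prop}\label{spec}
We have $P=0$ on $\ker A$. On $(\ker A)^\perp$ the spectrum of $A$ is purely absolutely continuous.
\end{prop}

The proof occupies the next three subsections. We use twice the following consequence of \eqref{norm} and \eqref{pflat}:
\begin{equation}\label{obs}
P[e^{-itA}\mathbf u]=0\ \text{ for all }t\quad\Longrightarrow\quad\mathbf u\in\ker A .
\end{equation}

\subsection{The kernel}
Fix $\varphi$. Let $a=\Delta^{-1}\Phi[q_\varphi]$ be the Newtonian potential on $\R^n$, and set $w=-\dv a$. Then $\dv da=\Phi[q_\varphi]+dw$. By \eqref{flux},
\[
q_\varphi+W(Nw)=\cD p',\qquad p':=\big(-\tfrac12h_\varphi-Nw\delta,\ e^{2\psi}da\big).
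\]
The fields $w$ and $da$ are smooth on $\R^n$ and $O(|x|^{1-n})$ at infinity. Since $c^{-1}N=e^\psi\simeq1+\rho^{-1}$, we get $\|p'\|<\infty$.

For a localized reduced solution, \eqref{test} and Lemma~\ref{ids} give
\[
\langle P,\varphi\rangle=\cU(q+W\nu,\cD p')=-\frac d{dt}\cK(p,p').
\]
For $\tau\in C_c^\infty(\Sigma)$ we have $\cK(\cT W\tau,p')=\kappa\int\tau\tr P[q_\varphi]=0$. So $\cK(p,p')=\cK(p^\flat,p')$ by Lemma~\ref{kin}. By density,
\[
\Big|\int_0^T\langle P[e^{-itA}\mathbf u],\varphi\rangle\,dt\Big|\le C_\varphi\|\mathbf u\|_\cH\qquad\text{for all }T\in\R,\ \mathbf u\in\cH .
\]
If $\mathbf u\in\ker A$, the integrand is constant, and so it vanishes.

\subsection{Nonzero eigenvalues}
Let $A\mathbf u=\omega\mathbf u$ with $\omega\in\R\setminus\{0\}$. Then $P=P[\mathbf u]\in H^{-1}(\R^n)$ satisfies
\[
\Delta P+\omega^2c^{-2}P+\theta*\pa P+\pa\theta*P+\theta*\theta*P=0\quad\text{on }\Sigma .
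\]
This elliptic system has real-analytic coefficients, so $P$ is real-analytic on $\Sigma$. Near infinity the coefficients are bounded with all their derivatives, so $P\in H^1(\{|x|>R\})$ for large $R$. Also $\omega^2c^{-2}=\omega^2+\gamma|x|^{-1}+O(|x|^{-2})$ with $\gamma$ real, and $\theta,\pa\theta=O(|x|^{-2})$.

By Lemma~\ref{rellich}, $P$ vanishes near infinity. As $\Sigma$ is connected, $P=0$. Now \eqref{obs} gives $\mathbf u=0$.

\subsection{The singular continuous spectrum}
Write \eqref{wave} as $\pa_t^2P+\bL P=0$. Let $\Delta_o$ be the scalar Laplacian of $g_o$, acting componentwise, and let $H^j_o$ be the Sobolev spaces of $g_o$. The metric $g_o$ is complete and has bounded curvature. Thus $-\Delta_o$ is self-adjoint and nonnegative on $L^2_o$, and by Bochner's formula its domain is $H_o^2$.

We measure the coefficients of a differential operator with respect to $c^2\pa_i\pa_j$, $c\,\pa_i$ and $1$. By \eqref{bg}, $\bL+\Delta_o$ is a first order operator whose coefficients tend to zero at every end.

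Fix $\varphi$ and put $F:=P[q_\varphi]$. Choose disjoint small balls about the centres, and the exterior of a large ball, all disjoint from $\operatorname{supp}\varphi$. Let $\chi$ be supported in these regions, radial in each, and equal to $1$ outside a compact subset of $\Sigma$. Define
\[
\Psi_\alpha(x):=e^{\alpha\chi}x\ \text{ in the outer region},\qquad\Psi_\alpha(x):=x_a+e^{-\alpha\chi/m}(x-x_a)\ \text{ in the ball about }x_a,
\]
and $\Psi_\alpha(x):=x$ elsewhere. For small real $\alpha$ this is a diffeomorphism, and composition with it is an isomorphism of $L_o^2$ and of $H_o^2$. Let
\[
\bL_\alpha v:=\big(\bL(v\circ\Psi_\alpha^{-1})\big)\circ\Psi_\alpha .
\]
Along rays, $U$ is a convergent power series in $|x|^{-1}$ near infinity, and $|x-x_a|^mU$ is a convergent power series in $|x-x_a|$ near $x_a$. Hence $\bL_\alpha:H_o^2\to L_o^2$ extends holomorphically to a disc $|\alpha|<\alpha_0$.

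The leading part of $c^2\Delta$ is homogeneous of degree $-2$ at infinity and of degree $2m$ at each centre. Consequently:
\begin{enumerate}
\item[(i)] the coefficients of $\bL_\alpha+e^{-2\alpha}\Delta_o$ tend to zero at every end;
\item[(ii)] the coefficients of $\bL_\alpha+\Delta_o$ are uniformly bounded, and those of second order are $O(|\alpha|)$.
\end{enumerate}
By (ii), $\|(\bL_\alpha+\Delta_o)(\lambda^2-\Delta_o)^{-1}\|\lesssim|\alpha|+\lambda^{-1}$ for $\lambda\ge1$. After shrinking $\alpha_0$, the operator $\bL_\alpha+\lambda^2$ is therefore invertible for $|\alpha|<\alpha_0$ and $\lambda\ge\lambda_0$. The function $\langle(\bL_\alpha+\lambda^2)^{-1}F,\varphi\rangle$ is holomorphic in $\alpha$. It is constant for real $\alpha$, because $\Psi_\alpha$ is the identity on the supports of $F$ and $\varphi$. Hence it is independent of $\alpha$.

Let $s\notin e^{-2\alpha}[0,\infty)$. Then $-e^{-2\alpha}\Delta_o-s:H^2_o\to L^2_o$ is invertible. By (i), we have $\|v\|_{H_o^2}\lesssim\|(\bL_\alpha-s)v\|_{L_o^2}$ for $v$ supported far enough out in the ends. A cutoff and interior ellipticity give
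\[
\|v\|_{H_o^2}\lesssim\|(\bL_\alpha-s)v\|_{L_o^2}+\|v\|_{H^1(Q)}\qquad(v\in H^2_o)
\]
for some compact $Q\subset\Sigma$. Thus $\bL_\alpha-s$ is semi-Fredholm on the connected set $\mathbb C\setminus e^{-2\alpha}[0,\infty)$. It is invertible at $s=-\lambda_0^2$, so its index is zero throughout. By the analytic Fredholm theorem, its inverse is meromorphic there.

Now let $P(t)=P[e^{-itA}\mathbf u_\varphi]$. This is a smooth solution of \eqref{wave} with compact support at each time, and $P(0)=F$, $\pa_tP(0)=0$. The standard energy inequality for $\pa_t^2-\Delta_o$ gives $\|P(t)\|_{H_o^1}\le Ce^{C|t|}$. Taking the Laplace transform, we obtain for $\omega=i\lambda$ with $\lambda$ large
\[
i\big((\omega-A)^{-1}\mathbf u_\varphi,\mathbf u_\varphi\big)_\cH=\int_0^\infty e^{i\omega t}\langle P(t),\varphi\rangle\,dt=-i\omega\big\langle(\bL_\alpha-\omega^2)^{-1}F,\varphi\big\rangle .
\]
With $\alpha=\pm i\alpha_0/2$, the right side continues the left side meromorphically from the upper half-plane across $\pm(0,\infty)$. By Stone's formula, the spectral measure of $\mathbf u_\varphi$ is absolutely continuous outside a countable set.

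Thus every $\mathbf u_\varphi$ is orthogonal to the singular continuous subspace. This subspace is invariant, and $P$ vanishes on it by \eqref{test}. By \eqref{obs} it is trivial. This completes the proof of Proposition~\ref{spec}.

\subsection{Proof of Theorem~\ref{thmB} and Corollary~\ref{corC}}
Let $\Pi$ be the orthogonal projection onto $\ker A$. By Proposition~\ref{spec} and the Riemann--Lebesgue lemma, $e^{-itA}\mathbf u\rightharpoonup\Pi\mathbf u$ for every $\mathbf u\in\cH$. Hence, as $t\to\pm\infty$,
\begin{equation}\label{conv}
P(t)\to0,\qquad p^\flat(t)\to p^\flat[\Pi\mathbf u].
\end{equation}
The convergence is weak in the norms of \eqref{norm}. By Lemma~\ref{orbit} it is strong in $H^{-1}_{\loc}\times L^2_{\loc}$.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $(q',p')\in\cC$. By Lemma~\ref{pot} and Cauchy--Schwarz, $|\cU(q(0),q')|\lesssim\|q(0)\|\,\cU(q',q')^{1/2}$. By Lemmas~\ref{ids}(c) and \ref{kin},
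\[
|\cK(p(0),p')|=|\cK(p(0),(p')^\flat)|\lesssim\|p(0)\|\,\cK(p',p')^{1/2}.
\]
So $\cE(u(0),\cdot)$ is represented on $\cC$ by a vector $\mathbf u\in\cH$ with $\|\mathbf u\|_\cH\lesssim\|u(0)\|$.

Let $u_\varphi$ be a localized reduced solution with data $\mathbf u_\varphi$. We apply Lemma~\ref{ids} to $u$ and a time translate of $u_\varphi$, and get
\[
\langle P[q(t)],\varphi\rangle=\cE(u(t),u_\varphi(0))=\cE(u(0),u_\varphi(-t))=(e^{-itA}\mathbf u,\mathbf u_\varphi)_\cH .
\]
Therefore
\begin{equation}\label{same}
P[q(t)]=P[e^{-itA}\mathbf u]\quad\text{on }\Sigma .
\end{equation}
The first two assertions now follow from \eqref{norm} and \eqref{conv}.

If the data have compact support, then $\mathbf u\in\cC$, and each $\pa_t^jP$ is bounded in $\dot H^{-1}$. Induction with \eqref{wave} and interior elliptic estimates bounds $P(t)$ in every $H^l_{\loc}$. Hence $P(t)\to0$ in $C^\infty_{\loc}$.
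\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
By Theorem~\ref{thmB}, $e^{-i\omega t}P(0)\to0$ in both time directions, so $P=0$. Then $X+d\nu$ is closed. As $\Sigma$ is simply connected, it equals $d\zeta$ for some $\zeta=e^{-i\omega t}\zeta_0$, and $\dot p=\cT W\zeta$.

Subtract \eqref{gauge} with $\tau=i\zeta/\omega$ and $\xi=0$. This gives $p=0$ and $X+d\nu=0$, and so $\dot q=G\beta$. Next subtract \eqref{gauge} with $\tau=0$ and $\xi=i\beta/\omega$. Now $q$, $p$ and $\beta$ vanish and $\nu$ depends only on $t$. This is \eqref{gauge} with $\tau$ a function of $t$ alone.
\end{proof}

\section{Convergence of the Metric and the Maxwell Field}\label{s5}

In this section $n=3$, so $m=1$, $e^\psi=U$ and $c=U^{-2}$. We use the following weighted estimate: a Fourier multiplier that is homogeneous of degree zero and smooth off the origin is bounded on $L^2(\varpi\,dx)$ for every Muckenhoupt weight $\varpi\in A_2$ \cite[Ch.~V]{Ste}. Both $\rho^{-2}$ and $U^{-2}\simeq\min(\rho,1)^2$ belong to $A_2(\R^3)$, since their exponents lie in $(-3,3)$.

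\begin{proof}[Proof of Theorem~\ref{thmD}]
Let $\mathbf u$ be as in \eqref{same}. Let $P$, $h^{TT}$, $X^T$, $p^\flat$ and $Z^\flat=X^T+d\zeta$ be evaluated along its orbit. By \eqref{conv}, $(h^{TT},X^T,\zeta)\rightharpoonup0$ in $\dot H^1\times L^2\times\cV$. These fields satisfy
\[
\Delta X^T=\dv P,\qquad\Delta h^{TT}=-2m(P-\pa X^T),\qquad\dv(N\nabla\zeta)=-\dv(NX^T).
\]
Interior estimates and Rellich's compactness theorem then show that they tend to zero strongly in $H^1_{\loc}\times L^2_{\loc}\times H^1_{\loc}$.

\smallskip\noindent
{\it 1. The slicing.}
By \eqref{same}, $dZ^\flat=P-P^t=dX$. Since also $\dv(NZ^\flat)=0$, elliptic regularity gives $Z^\flat\in C(\R;C^\infty(\Sigma))$. As $\Sigma$ is simply connected, we can choose $\tau$ with $\tau(0)=0$ and $d\dot\tau=Z^\flat-X-d\nu$. After adding \eqref{gauge}, we have $X+d\nu=Z^\flat$ and $\dot p=\cT[P,Z^\flat]$. By \eqref{pflat},
\[
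p(t)=p(0)-p^\flat(0)+p^\flat(t).
\]
Hence $p$ is continuous in $t$ for the norm $\|\cdot\|$, and $\|p(t)\|\lesssim\|u(0)\|$. By \eqref{conv}, $p(t)$ converges to some $(k_\infty,B_\infty)$, weakly in this norm and strongly in $L^2_{\loc}$.

Spatial gauge transformations change neither $p$ nor $X+d\nu$. We use one that vanishes at $t=0$ to make $\beta=0$. Then
\begin{equation}\label{qint}
q(t)=q(0)+\cD\bar p,\qquad\bar p=(\bar k,\bar B):=\int_0^tp\,ds .
\end{equation}

\smallskip\noindent
{\it 2. The positions.}
We can write $\cD\bar p=(-2\bar k,\dv(U^{-3}\bar B)+Y)$. Here $\bar k$ and $U^{-3}\bar B$ lie in $U^{-2}L^2$, and $Y\in L^2$ because $U^{-2}\theta$ is bounded. So \eqref{qint} defines $q(t)$ as an element of $(\dot H^1+L^2)\times H^{-1}$ on all of $\R^3$.

We claim that \eqref{same} holds on $\R^3$. The difference of its two sides is supported at the centres. Its value on a test tensor $\varphi$ therefore equals its value on $\eta_\epsilon\varphi$, where $\eta_\epsilon$ is a cutoff to $\{\rho<\epsilon\}$. That value is at most
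\[
C_t\big(\|\pa(\eta_\epsilon\varphi)\|_{L^2}+\|U^{-2}\pa^2(\eta_\epsilon\varphi)\|_{L^2}\big)=O(\epsilon^{1/2}),
\]
which proves the claim. The Fourier argument of Lemma~\ref{pot} now gives
\begin{equation}\label{yorkt}
q(t)=(h^{TT},X^T)(t)+Wf(t)+L\xi(t).
\end{equation}

Since $\rho^{-1}\lesssim U^2$, formula \eqref{qint} shows that $h\in C^1(\R;L^2(\rho^{-2}dx))$ with $\dot h=-2k$. By the weighted estimate, $f$ and $\pa\xi$ are bounded linear functions of $h$ in $L^2(\rho^{-2}dx)$. Let $z_a(t)$ be the value of $\xi(t)$ at $x_a$ in the sense of Lemma~\ref{hardy}(b). We fix the additive constant in $\xi$ by $\sum M_az_a=0$.

Then $\dot z$ and $\rho^{-1}\pa\dot\xi\in L^2$ are bounded linear functions of $U^2k\in L^2$. So they are bounded by $\|u(0)\|$, the velocity $\dot z$ converges, and $\dot\xi$ converges weakly. The divergence of the trace-free part of $h$ equals $\Delta\xi+\frac13\nabla\dv\xi$. This elliptic equation shows that $\xi\in C^1(\R;C^\infty(\Sigma))$, and that $\dot\xi$ converges strongly in $H^1_{\loc}$.

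\smallskip\noindent
{\it 3. The radiation.}
Let $F:=\Phi[(h^{TT},X^T)]=U(X^T-h^{TT}\theta)$. Hardy's inequality gives $\|U^{-1}F\|_{L^2}\lesssim\|P\|_{\dot H^{-1}}$. For test fields $F$, the weighted estimate and Lemma~\ref{hardy}(a) show that $\tilde w:=-\Delta^{-1}\dv F$ satisfies
\[
\|U^{-1}\pa\tilde w\|_{L^2}+\|\rho^{-1}U^{-1}\tilde w\|_{L^2}\lesssim\|U^{-1}F\|_{L^2}.
\]
We extend the map $F\mapsto\tilde w$ by density. Since $U$ is locally square integrable on $\R^3$, the identity $\dv(F+d\tilde w)=0$ continues to hold across the centres. Put
\[
\tilde f:=N\tilde w,\qquad\tilde q=(\tilde h,\tilde X):=(h^{TT},X^T)+W\tilde f .
\]
Then $\|\tilde f\|_{\dot H^1}+\|\tilde q\|\lesssim\|u(0)\|$, and $\dv\Phi[\tilde q]=0$ on $\R^3$. As $t\to\pm\infty$, we have $\tilde f\rightharpoonup0$ in $\dot H^1$ and $F\to0$ in $L^2_{\loc}$. Interior estimates give $\tilde f\to0$ in $H^1_{\loc}$. Hence $\tilde q\to0$ in $H^1_{\loc}\times L^2_{\loc}$.

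\smallskip\noindent
{\it 4. The Majumdar--Papapetrou part.}
Rewrite \eqref{yorkt} as
\[
q=\tilde q+W(Nw)+G\xi,\qquad w:=U(f-\tilde f)-\xi\cdot\nabla U .
\]
By the Gauss law and \eqref{flux}, $w$ is harmonic on $\Sigma$. We have $\rho^{-1}(f-\tilde f)\in L^2$. Together with Lemma~\ref{hardy}(b), this shows that $w-w_{0,z}$ is square integrable near each centre. Its singularity there is thus a multiple of $|x-x_a|^{-1}$. The same bounds give $\rho^{-1}w\in L^2$ near infinity. An entire harmonic function with this last property vanishes, so $w=w_{\mu,z}$ for some $\mu(t)$.

Let $\eta_a\in C_c^\infty(\R^3)$ equal $1$ near $x_a$ and $0$ near the other centres. By \eqref{flux} and Step 3,
\[
\int\Phi[q(t)]\cdot\nabla\eta_a=\int\nabla w\cdot\nabla\eta_a=4\pi\mu_a .
\]
By \eqref{qint} and \eqref{flux}, the left side does not depend on $t$. So $\mu$ is constant, and $|\mu|\lesssim\|u(0)\|$.

Now subtract the pure gauge solution generated by $\xi$. We obtain $q=\tilde q+W(Nw_{\mu,z})$ and $\beta=-\dot\xi$. The identity $X+d\nu=Z^\flat$ gives
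\[
\nu=-Nw_{\mu,z}+\tilde\nu+C(t),\qquad\tilde\nu:=\zeta-\tilde f .
\]
The function $C(t)$ is removed by \eqref{gauge} with $\tau$ depending only on $t$. This proves (1) and (2).

\smallskip\noindent
{\it 5. The final states.}
As $T\to\infty$, we have $z(T+t)-z(T)\to tv$. Hence $u(T+t)-u_{0,z(T)}$ converges in distributions to $u_{\mu,tv}+u_\infty$, which therefore solves the linearized equations. The final state depends linearly on $u$. So it suffices to show that those with $\mu=v=0$ form a finite-dimensional space modulo pure gauge.

For such a state, dropping the subscript $\infty$, we have $\cD p+G\beta=0$. Identify two-forms with vectors, and set $a:=U^4\beta$ and $\Omega:=\curl a$. By \eqref{flux} and simple connectivity, there is a function $\chi$ such that
\[
k=\sym\pa\beta+(\beta\cdot\theta)\delta,\qquad B=N\theta\times a+U^2\nabla\chi .
\]
Then $\pi=\sym\pa a-(\dv a)\delta-2(\theta\otimes a+a\otimes\theta)+2(\theta\cdot a)\delta$. Using $\dv\theta=-|\theta|^2$, the last two constraints in \eqref{con} become
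\[
\dv(N\Omega+U^2\nabla\chi)=0,\qquad\curl(U^{-4}\Omega+4N\nabla\chi)=0 .
\]
Write $U^{-4}\Omega+4N\nabla\chi=\nabla\eta$, and put $V:=U^2\chi$ and $H:=U\eta-2\chi$. The first constraint and $\dv\Omega=0$ are equivalent to
\[
\Delta V=\dv\big(U^3\nabla(NH)\big),\qquad\Delta H=0\qquad\text{on }\Sigma .
\]

By (1) and Poincar\'e's inequality on dyadic annuli, $V$ and $H$ lie in $(\rho+\rho^{-1})^lL^2$ for a fixed $l$. Harmonic functions on $\Sigma$ in this space have poles of bounded order and bounded polynomial growth. They therefore form a finite-dimensional space. Now $H$ is harmonic, and $V$ is harmonic when $H=0$, so the pairs $(V,H)$ range over a finite-dimensional space. If $V=H=0$, then $\chi=0$ and $\Omega=0$. In that case $a=-\nabla\tau$ for some time-independent $\tau$, and the state is \eqref{gauge}. This proves (3).
\end{proof}

\appendix
\section{Hardy Inequalities and a Rellich-Type Lemma}

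\begin{lemma}\label{hardy}
{\rm(a)} For $s\ge0$ and $v\in C_c^\infty(\R^n)$, we have $\int N^s\rho^{-2}|v|^2\lesssim\int N^s|\pa v|^2$.

{\rm(b)} Let $n=3$ and $\rho^{-1}\pa\xi\in L^2$. Then $\rho^{-2}\xi\in L^2$ near infinity, and there are unique $z_a$ with $\rho^{-2}(\xi-z_a)\in L^2$ near $x_a$. If $\sum M_az_a=0$, then $|z|$ and the local $H^1$ norms of $\xi$ are bounded by $C\|\rho^{-1}\pa\xi\|_{L^2}$.
\end{lemma}

\begin{proof}
(a) Outside fixed small balls about the centres, this is Hardy's inequality on an exterior domain. Near $x_a$, multiply $v$ by a cutoff and use Hardy's inequality with the weight $|x-x_a|^{sm}$. The exterior estimate controls the error from the cutoff.

(b) In polar coordinates about $x_a$, with norms in $L^2(\mathbb S^2)$, the hypothesis says that
\[
\int_0^{r_0}\|\pa_r\xi\|^2+r^{-2}\|\nabla_{\mathbb S^2}\xi\|^2\,dr<\infty .
\]
The first term shows that $\xi$ has a limit in $L^2(\mathbb S^2)$ as $r\to0$. The second shows that this limit is a constant $z_a$. The one-dimensional Hardy inequality bounds $\int_0^{r_0} r^{-2}\|\xi-z_a\|^2dr$, and it applies in the same way near infinity. The last assertion follows from Poincar\'e's inequality on a bounded connected region.
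\end{proof}

The next lemma adapts Kato's argument \cite{Kat} to systems with first order terms.

\begin{lemma}\label{rellich}
Let $\omega\neq0$ and $\gamma$ be real. Let $v\in H^1(\{r>R\};\mathbb C^d)$ be smooth, where $r=|x|$, and suppose that
\[
|\Delta v+(\omega^2+\gamma/r)v|\le Cr^{-2}(|v|+|\pa v|).
\]
Then $v=0$ for large $r$.
\end{lemma}

\begin{proof}
View $y=r^{(n-1)/2}v$ as a function of $r$ with values in $L^2(\mathbb S^{n-1})$, and let $\Lambda=(-\Delta_{\mathbb S^{n-1}})^{1/2}$. For $\ell\ge1$ put $b=\ell r^{-2/5}$ and $\eta=r^{-3/4}$. For $\ell=0$ put $b=\eta=0$. Let $\phi=\frac53\ell r^{3/5}$ and $y_\ell=e^\phi y$. Then
\begin{gather*}
y_\ell''-2by_\ell'+(\omega^2+\gamma/r+b^2-b')y_\ell-r^{-2}\Lambda^2y_\ell=E_\ell,\\
\|E_\ell\|\le C'r^{-2}\big((1+b)\|y_\ell\|+\|y_\ell'\|+r^{-1}\|\Lambda y_\ell\|\big),
\end{gather*}
with $C'$ independent of $\ell$. Define
\[
Q:=\omega^2+\gamma/r+b^2-b'-\eta,\qquad F_\ell:=\|y_\ell'\|^2+Q\|y_\ell\|^2-r^{-2}\|\Lambda y_\ell\|^2 .
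\]
Differentiation gives
\[
(rF_\ell)'=(1+4rb)\|y_\ell'\|^2+(rQ)'\|y_\ell\|^2+r^{-2}\|\Lambda y_\ell\|^2+2r\operatorname{Re}(E_\ell-\eta y_\ell,y_\ell').
\]
For large $r$, uniformly in $\ell$,
\[
(rQ)'=\omega^2+\frac{b^2}5-\frac{4b}{25r}-\frac\eta4\ge\frac{\omega^2+b^2}{10}.
\]
For $\ell\ge1$ we also have $2r\eta\|y_\ell\|\|y_\ell'\|\le rb\|y_\ell'\|^2+r^{-1/10}\|y_\ell\|^2$. The term containing $E_\ell$ is $O(r^{-1})$ times the sum of the three positive terms. So there is $R_1$, independent of $\ell$, such that $rF_\ell$ is nondecreasing on $[R_1,\infty)$.

Since $F_0$ is integrable, it follows that $F_0\le0$ on $[R_1,\infty)$. Moreover
\[
e^{-2\phi}F_\ell=F_0+b\,(\|y\|^2)'+(2b^2-b'-\eta)\|y\|^2 .
\]
Suppose that $y(r_1)\ne0$ for some $r_1\ge R_1$. Fix $\ell$ so large that $F_\ell(r_1)>0$. Then $F_\ell>0$ on $[r_1,\infty)$. For large $r$ we have $2b^2-b'-\eta<0$, and the last identity gives $(\|y\|^2)'>0$. This contradicts the integrability of $\|y\|^2$.
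\end{proof}

\end{document}
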